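# Coulomb's law for arbitrary holes in periodic dimer models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ciucu's electrostatic conjecture: the correlation of distant holes in a random lozenge tiling is asymptotic to the product of their individual correlations times $\prod_{i<j}d_{ij}^{\,q_iq_j/2}$. The holes may have arbitrary shapes, charges and positions. The result holds on every periodic planar bipartite graph in the generic liquid phase, with a uniform error term. The correlation of a hole is positive exactly when its complement can be tiled. For lozenge tilings we evaluate it in closed form for every triangle and every shamrock.

## 1. Introduction

Product formulas count the tilings of hexagons with certain holes, for example a central shamrock (Ciucu–Krattenthaler [CK]) or a shamrock on the boundary (Lai [La]). They are known only for special holes in special positions. Much of their interest comes from a question of Fisher and Stephenson [FS]: how do holes in a sea of dimers interact? Ciucu conjectured that arbitrary holes interact like electric charges in the plane ([C08, Conjecture 1], restated as [CF, Conjecture 3]).

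The best previous results that we know of are these.

- Ciucu proved the law for triangular holes of even sides [C09], and for symmetric configurations containing one monomer [C05]. He extended the case of holes of side two to periodic graphs in the generic liquid phase [C17].
- On the square lattice, Hartwig [Ha] treated two monomers along a diagonal, and Ciucu [C14] treated collinear defects of any charge.
- Dubédat [Du] treated unit holes in arbitrary positions on the square lattice, within the framework of Temperleyan isoradial graphs. The hexagonal lattice is not such a graph.
- Ciucu and Fischer [CF] treated one symmetric configuration with three odd triangles, assuming a conjectured product formula. They also predicted the constants for triangles and bowties.

The main obstacle is that removing an odd hole destroys Kasteleyn's sign condition, so the correlation is no longer a determinant of bounded size.

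### Setting

Let $G$ be a connected, locally finite, simple plane bipartite graph with black vertices $B$, white vertices $W$ and positive edge weights. Assume that these data are invariant under a lattice of translations $\Lambda\cong\mathbb Z^2$, and that $G/\Lambda$ is finite with equally many vertices of each colour. Let $K(w,b)$ be a real periodic Kasteleyn matrix. Let $\widehat K(\theta)$ be its action on functions satisfying $f(b+x)=e^{i\theta\cdot x}f(b)$, and put $P=\det\widehat K$ on $(\mathbb R/2\pi\mathbb Z)^2$.

We assume one of the following, with $\gamma\ne0$ and with $\mathbf p=(p_1,p_2)\in\mathbb C^2$ having linearly independent real and imaginary parts.

- **(L1)** $P$ has exactly two zeros $\pm\theta_0$, and $P(\theta_0+\xi)=\gamma\,\mathbf p\cdot\xi+O(|\xi|^2)$.
- **(L2)** $P$ has one zero $\theta_0=-\theta_0$, the matrix $\widehat K(\theta_0)$ has corank two, and $P(\theta_0+\xi)=\gamma|\mathbf p\cdot\xi|^2+O(|\xi|^3)$.

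Case (L1) is the generic liquid phase of Kenyon–Okounkov–Sheffield [KOS]. It includes uniform lozenge and domino tilings. Case (L2) is the nodal situation that occurs for Temperleyan graphs.

Apply a linear map to the plane $\mathbb C$ so that $(k,l)\in\mathbb Z^2$ acts as translation by $p_2k-p_1l$. For uniform lozenge and domino tilings this gives the usual metric, and we scale $\mathbf p$ to get the usual unit of length.

A *hole* is any finite set $O$ of vertices. Its *charge* is $q(O)=|O\cap B|-|O\cap W|$. Write $Z$ for the weighted number of perfect matchings, and $G_N=G/N\Lambda$.

**Theorem A.** *There is a translation invariant function $\omega\ge0$ on holes with the following properties.*

1. *If $q(O)=0$, then $\omega(O)=\lim_{N\to\infty}Z(G_N\setminus O)/Z(G_N)$.*
2. *Fix holes $O_1,\dots,O_n$ with any charges $q_1,\dots,q_n$. For $x_i\in\Lambda$, as $R=\min_{i<j}|x_i-x_j|\to\infty$,*
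$$\omega\Big(\bigcup_i(O_i+x_i)\Big)=\Big(\prod_i\omega(O_i)+O(R^{-1/4})\Big)\prod_{i<j}|x_i-x_j|^{q_iq_j/2}.$$
*The error is uniform in the positions. The distances need not be comparable.*
3. *$\omega(O)>0$ if and only if $G\setminus O$ has a perfect matching.*

*The function $\omega$ is unique up to a factor $t^{q(O)}$ with $t>0$.*

For uniform lozenge tilings, fix $t$ so that the two monomers have equal correlation. Ciucu defines the correlation of neutral holes by (1). He extends it to charged holes by sending compensating monomers to infinity and normalising. By (2), his limits exist and equal $\omega$. Thus Theorem A proves his conjecture.

The shamrock $S_{m,a,b,c}$ is a lattice triangle of side $m$ with oppositely oriented triangles of sides $a,b,c$ attached at its vertices. Let $\mathrm H(s)$ be the Barnes $G$-function at $s+1$. Then $\mathrm H(s+1)=\Gamma(s+1)\mathrm H(s)$ and $\mathrm H(k)=0!\,1!\cdots(k-1)!$.

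**Theorem B.** *For uniform lozenge tilings and integers $m,a,b,c\ge0$, with $n=m+a+b+c$,*
$$\omega(S_{m,a,b,c})=\frac{3^{n^2/8}}{(2\pi)^{n/2}}\,\mathrm H(n/2)^2\;\frac{\mathrm H(m)^3\,\mathrm H(a)\mathrm H(b)\mathrm H(c)}{\mathrm H(m+a)\mathrm H(m+b)\mathrm H(m+c)}.$$

For triangles and bowties these are the constants predicted in [CF]. Even triangles were treated in [C09]. The ratio $\omega(S_{m,a,b,c})/\omega(S_{m,a+b+c,0,0})$ agrees with the limit found in [CK] at the centre of a large hexagon.

**Method.** Like Dubédat, we use Kasteleyn operators with monodromy and move one hole at a time; compare also [CHI]. We invert these operators by a parametrix that needs no exact solvability (§3–4). The force on a hole is then identified from translation invariance, which acts as Newton's third law (§5). Positivity comes from an index formula and a maximum principle, related to the one behind the T-graphs of Kenyon and Sheffield [KS] (§7).

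## 2. The operator without holes

We identify vertices with their positions $z\in\mathbb C$ and write $\langle z\rangle=1+|z|$. Let $K^{-1}$ be the inverse Fourier transform of $\widehat K^{-1}$.

If $Kf=0$ and $gK=0$, then $J(wb)=g(w)K(w,b)f(b)$ is a divergence-free flow, which we denote by $gKf$. Its *mean current* is the average per fundamental domain of $\sum J(wb)(x_b-x_w)$, where $x_y\in\mathbb Z^2$ is the cell containing $y$. The next lemma is standard (compare [KOS]).

**Lemma 1.** *There are functions $u,\tilde u$ on $B$ and $v,\tilde v$ on $W$, multiplied under translation by $e^{i\theta_0\cdot x}$ and $e^{-i\theta_0\cdot x}$ respectively, with the following properties.*

(a) *$Ku=K(zu+\tilde u)=0$ and $vK=(zv+\tilde v)K=0$. The functions $u,\bar u$ are linearly independent, as are $v,\bar v$.*

(b) *$K^{-1}(b,w)=2\operatorname{Re}\dfrac{u(b)v(w)}{b-w}+O(\langle b-w\rangle^{-2})$.*

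(c) *The mean current of $vKu$ is a nonzero multiple of $\mathbf p$. That of $vK\bar u$ is zero.*

*Proof.* Consider the pairing $-i\,d\widehat K_{\theta_0}(\xi)$ between the left and right kernels of $\widehat K(\theta_0)$. It equals the mean current paired with $\xi$.

In case (L1) the kernels are spanned by vectors $v,u$, which we scale so that the pairing is $\mathbf p\cdot\xi$. The flow $vK\bar u$ oscillates and has mean current zero. In case (L2) the pairing is a real $2\times2$ pencil with determinant proportional to $|\mathbf p\cdot\xi|^2$. It equals $\operatorname{diag}(\mathbf p\cdot\xi,\bar{\mathbf p}\cdot\xi)$ in suitable bases $v,\bar v$ and $u,\bar u$. This gives (c).

For $\xi_0=(p_2,-p_1)$, the vector $d\widehat K(\xi_0)u$ is annihilated by the left kernel, so it lies in the range of $\widehat K(\theta_0)$. Modulo that range, $K(zu)=-i\,d\widehat K(\xi_0)u$. This gives $\tilde u$, and $\tilde v$ is found in the same way.

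By the Schur complement formula, the singular parts of $\widehat K^{-1}$ are $uv/(i\mathbf p\cdot\xi)$ at $\theta_0$ and $\bar u\bar v/(i\bar{\mathbf p}\cdot\xi)$ at $-\theta_0$. The $k$-th derivatives of the remainder are $O(|\xi|^{-k})$, so its Fourier coefficients decay quadratically. The inverse Fourier transform of $1/(i\mathbf p\cdot\xi)$ is a nonzero multiple of $1/z$. Rescaling $v$ gives (b). ∎

## 3. Twisted operators and defects

Translate $G$ so that $0$ lies inside a face. For distinct $x_1,\dots,x_n\in\Lambda$ and integers $q_i$, put
$$F=\prod_i(z-x_i)^{q_i/2},\qquad A=F'/F,\qquad \Theta=\bar F/F,\qquad d=\min_i\langle z-x_i\rangle,$$
$$L(w,b)=K(w,b)\exp\int_w^bA\,dz,$$
where the integral is along the edge. The functions $A$ and $\Theta$ are single-valued, and $L\Theta=\Theta\bar L$.

Choose one of the values of $F$ at each vertex. Then $FLF^{-1}$ is $K$ with some signs changed. The product of these changes is $(-1)^{q_i}$ around the face containing $x_i$, and $1$ around every other face. For one charge $q$ at $0$, write $L_q$ for $L$, take the principal value $F_q=z^{q/2}$, and set $K_q=F_qL_qF_q^{-1}$. The matrix $K_q$ depends only on the parity of $q$, and $K_0=K$.

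A *$q$-matrix* $D$ is obtained from $K_q$ by adjoining finitely many zero rows and columns, called *auxiliary*, and then changing finitely many entries. Auxiliary indices are placed at $0$, with $F_q=1$ there. Other functions and kernels on the vertices are extended to them by zero. Put $\mathcal L_D=F_q^{-1}DF_q$.

**Gluing.** Given $q_i$-matrices $D_i$ and well separated points $x_i$, choose the values of $F$ so that near $x_i$
$$F(z)=F_{q_i}(z-x_i)H_i(z),$$
with $H_i$ holomorphic. Near $x_i$ the matrix $FLF^{-1}$ is a translate of $K_{q_i}$. Replace it there by the translate of $D_i$. Call the result $\mathcal K$, and put $\mathcal L=F^{-1}\mathcal KF$. Other choices of values change $\mathcal K$ only by signs of rows and columns, and do not change $\mathcal L$.

If $q=\sum q_i$ and we choose $F$ so that $F/F_q\to1$ at infinity, then $\mathcal K$ is itself a $q$-matrix. Gluing it to further distant matrices gives, up to such signs, the same result as gluing all the pieces at once. The case $n=1$ shows that a translate of a $q$-matrix is a $q$-matrix after a change of signs.

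Constants below may depend on $G$ and the $D_i$, but not on the $x_i$. Every statement has a transposed version, obtained by exchanging colours and negating charges.

**Function spaces.** We regard $\mathcal L$ as an operator from $X=\{f\in\ell^4:\mathcal Lf\in\ell^{4/3}\}$, with the graph norm, to $\ell^{4/3}$. Call $D$ *regular* if $\mathcal L_D$ is bijective.

Let $\eta_\rho$ be a cutoff equal to $1$ on $|z|\le\rho$ and $0$ on $|z|\ge2\rho$, with Lipschitz constant $1/\rho$. For large $\rho$, Hölder's inequality gives
$$\|[\mathcal L,\eta_\rho]f\|_{4/3}\le C\|f1_{|z|\ge\rho/2}\|_4.$$
Hence finitely supported functions are dense in $X$. It follows that $\langle g,\mathcal Lf\rangle=\langle g\mathcal L,f\rangle$ for $f\in X$ and $g$ in the transposed space.

We use two convolution bounds on $\ell^{4/3}$. The kernel $\langle z\rangle^{-1}$ maps it to $\ell^4$ (Hardy–Littlewood–Sobolev), and $\langle z\rangle^{-2}$ maps it to $\ell^2$ (Young). In particular $K$ is regular, with inverse $K^{-1}$.

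**Lemma 2.** *There is a kernel $Q(b,w)=O(\langle b-w\rangle^{-1})$ such that $\mathcal LQ=I+E$ with*
$$|E(w,w')|\le \frac{C}{d(w)^2\langle w-w'\rangle}+\frac{C}{d(w)\langle w-w'\rangle^2}.\tag{3.1}$$
*The operator $\mathcal L$ is Fredholm, and its cokernel is dual to $\{g\in\ell^4:g\mathcal L=0\}$.*

*Proof.* Put
$$T(b,w)=\tfrac12K^{-1}(b,w)+i\operatorname{Im}\Big[\Big(\frac{u(b)}{b-w}-\frac{\tilde u(b)}{(b-w)^2}\Big)v(w)\Big].$$
By Lemma 1 and Taylor's formula,
$$T+\bar T=K^{-1},\qquad T(b,w)=\frac{u(b)v(w)}{b-w}+O(\langle b-w\rangle^{-2}),\qquad KT(w,w')=O(\langle w-w'\rangle^{-3}).$$
Define
$$Q_+(b,w)=T(b,w)+\frac{A(b)\tilde u(b)v(w)}{b-w},\qquad Q=Q_++\Theta\,\bar Q_+\Theta^{-1}.$$
On each edge, $L(w,b)=K(w,b)\big(1+A(w)(b-w)+O(d(w)^{-2})\big)$. For $w\ne w'$, up to errors of the form (3.1), we get
$$(LQ_+-KT)(w,w')=\frac{A(w)v(w')}{w-w'}\sum_bK(w,b)\big((b-w)u(b)+\tilde u(b)\big)=0.$$
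The diagonal entries are $O(1/d)$, which is also of that form. So, up to such errors, $LQ=KT+\Theta K\bar T\Theta^{-1}$. Since $|\Theta(w)-\Theta(w')|\le C\langle w-w'\rangle/d(w)$, this equals $K(T+\bar T)=I$ up to another such error. The finite changes near the $x_i$ preserve (3.1).

By the convolution bounds and Hölder's inequality, the part of $E$ in the rows $d>\rho$ has norm on $\ell^{4/3}$ at most
$$C\|d^{-2}1_{d>\rho}\|_2+C\|d^{-1}1_{d>\rho}\|_4=O(\rho^{-1/2}).\tag{3.2}$$
Thus $E$ is compact, and $\mathcal L$ has closed range of finite codimension. By density, the annihilator of the range is the kernel of the transpose. The transposed argument shows that $\ker\mathcal L$ is finite dimensional. ∎

Regular $q$-matrices exist for every $q$. First adjoin auxiliary indices to make the index zero. Then add a finite matrix that maps the kernel isomorphically onto a complement of the range.

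**Proposition 3.** *If all $D_i$ are regular and $R=\min|x_i-x_j|$ is large, then $\mathcal L$ is bijective and $\|\mathcal L^{-1}\|_{\ell^{4/3}\to\ell^4}\le C$.*

*Proof.* For one regular $D$, the operator $\mathcal L_DQ$ has index zero, and $\mathcal L_D$ maps finitely supported functions onto a dense subspace. So there is a finite matrix $Y_D$ such that
$$\mathcal L_D(Q+Y_D)=I+E_D\quad\text{is invertible on }\ell^{4/3}.\tag{3.3}$$
Add the translates of the $Y_{D_i}$ to the parametrix of $\mathcal L$. The new error $E$ still satisfies (3.1). By the formula for $Q$, its entries near $x_i$ converge to those of $E_{D_i}$ as $R\to\infty$.

Let $E^\rho$ retain only the entries whose two indices lie within distance $\rho$ of the same $x_i$. Then $\|E-E^\rho\|\to0$ as $\rho\to\infty$, uniformly for $R>2\rho$. Indeed, (3.2) controls the rows with $d>\rho_1$. For fixed $\rho_1$, each of the boundedly many other rows of $E-E^\rho$ has $\ell^4$ norm $O(\rho^{-1/2})$. The same holds for each $E_{D_i}$.

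Choose $\rho$ large and then $R$ large. Then $I+E$ is a small perturbation of $I+\bigoplus_iE_{D_i}^\rho$, whose inverse is bounded independently of $\rho$. So $\mathcal L$ has a uniformly bounded right inverse. Its transpose is also onto, so $\mathcal L$ is injective. ∎

**Lemma 4.** *The index of $L_q$ is $q$. Moreover $\ker L_2=\operatorname{span}(u/z,\bar u/z)$.*

*Proof.* Let $\iota(q)$ be the index. A regular $q$-matrix has $\iota(q)$ more auxiliary rows than columns. By Proposition 3, the operator $L$ with two distant charges $q,q'$ has index $\iota(q)+\iota(q')$. Outside a finite set, $L$ is conjugate to $L_{q+q'}$ by a function tending to $1$. Hence $\iota$ is additive, and it suffices to treat $L_2=z^{-1}Kz$.

Its cokernel is zero because $K$ is regular. Suppose $Kf=0$ and $f/z\in\ell^4$. Then $\eta_\rho f=K^{-1}s_\rho$, where $s_\rho=[K,\eta_\rho]f$ is supported on $|z|\asymp\rho$ and $\|s_\rho\|_1=O(\rho^{3/2})$. For each fixed $b$, Lemma 1(b) gives
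$$f(b)=\alpha_\rho u(b)+\beta_\rho\bar u(b)+O(\rho^{-1/2}),$$
with $\alpha_\rho,\beta_\rho$ independent of $b$. So $f\in\operatorname{span}(u,\bar u)$ and $\iota(2)=2$. ∎

A *defect of charge $q$* is a $q$-matrix whose number of auxiliary rows minus auxiliary columns is $q$. By Lemma 4, defects have index zero, and every regular $q$-matrix is a defect. To compare two defects of the same charge, we pad them with identity blocks so that their index sets agree.

For a defect $D$, let $D[b_1,b_2]$ be $D$ with two new rows $\delta_{b_1},\delta_{b_2}$. Its charge is larger by $2$. By Lemma 4, $K[b_1,b_2]$ is regular whenever $u(b_1)\bar u(b_2)\notin\mathbb R$.

## 4. The inverse near a defect

For a holomorphic function $h$, put $[h]=hu+(h'+Ah)\tilde u$. Taylor's formula for $Fh$ and Lemma 1(a) give
$$\mathcal L[1]=O(d^{-2}),\qquad \mathcal L[(z-x_i)^{-1}]=O(d^{-2}\langle z-x_i\rangle^{-1}).\tag{4.1}$$
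The same bounds hold with $\Theta\overline{[h]}$ in place of $[h]$. Below, $r=\langle z\rangle$, and $\varepsilon>0$ is arbitrarily small.

**Lemma 5.** *Let $D$ be regular of charge $q$, and let $\Theta_q=\bar F_q/F_q$.*

(a) *If $s$ is finitely supported, then there are $\alpha,\beta$, linear in $s$, with*
$$\mathcal L_D^{-1}s=\alpha\,u/z+\beta\,\Theta_q\bar u/\bar z+O(r^{-2+\varepsilon}).$$

(b) *There are solutions of $\mathcal L_D\varphi_\pm=0$ with $\varphi_+=u+O(r^{-1+\varepsilon})$ and $\varphi_-=\Theta_q\bar u+O(r^{-1+\varepsilon})$.*

*Proof.* Let $s=O(r^{-2})$. By (3.3), $\mathcal L_D^{-1}s=(Q+Y_D)h$, where $h=s-E_Dh$ lies in $\ell^{4/3}$. By Hölder's inequality, $r^{-1}*|h|$ is bounded. Applying (3.1) three times gives in turn
$$h=O(r^{-1}),\qquad h=O(r^{-2+\varepsilon}),\qquad E_Dh=O(r^{-3+\varepsilon}).$$
In particular $\mathcal L_D^{-1}s=O(r^{-1+\varepsilon})$. For (b), take $\varphi_+=[1]-\mathcal L_D^{-1}(\mathcal L_D[1])$, and do the same with $\Theta_q\overline{[1]}$.

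In (a) we have $h=O(r^{-3+\varepsilon})$. For $|w|\le|b|/2$,
$$Q_+(b,w)=u(b)v(w)/b+O(\langle w\rangle|b|^{-2}).$$
Sum this and its conjugate counterpart against $h$. The errors and the terms with $|w|>|b|/2$ contribute $O(|b|^{-2+\varepsilon})$. This proves (a), with $\alpha=\sum vh$ and $\beta=\sum\bar v\Theta_q^{-1}h$. ∎

Write $\mathcal K^{-1}=F\mathcal L^{-1}F^{-1}$, and define $D^{-1}$ similarly. Put
$$R_i=\min_{j\ne i}|x_i-x_j|,\qquad a_i=\sum_{j\ne i}\frac{q_j}{2(x_i-x_j)}.$$

**Proposition 6.** *Let all $D_i$ be regular and let $R$ be large. For fixed indices $b,w$,*
$$\mathcal K^{-1}(x_i+b,x_i+w)=D_i^{-1}(b,w)+a_iU_+(b,w)+\bar a_iU_-(b,w)+O(R_i^{-5/4}),\tag{4.2}$$
*where $U_\pm$ depend only on $D_i$. For $j\neq i$, $\mathcal L^{-1}(x_i+b,x_j+w)=O(R^{-1/2})$.*

*Proof.* Translate $x_i$ to $0$, and write $D=D_i$, $q=q_i$ and $H=H_i/H_i(0)$. On $|z|\le R_i/2$, the functions $H^{\pm1}$ are bounded and
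$$\mathcal L=H^{-1}\mathcal L_DH,\qquad H=1+a_iz+O(|z|^2/R_i^2),\qquad \Theta=\tau\Theta_q\bar H/H,$$
where $\tau$ is a constant of modulus one.

The row $g=\mathcal L_D^{-1}(b,\cdot)$ is $O(1/r)$ by the transposed Lemma 5. For large $\rho\le R_i/5$, it follows that $(\eta_\rho Hg)\mathcal L-H(b)\delta_b$ has $\ell^{4/3}$ norm $O(\rho^{-1/2})$. Proposition 3 gives
$$\|\mathcal L^{-1}(b,\cdot)1_{|z|\ge2\rho}\|_4=O(\rho^{-1/2}).\tag{4.3}$$
This proves the last assertion.

Let $\alpha,\beta$ be the coefficients of $\mathcal L_D^{-1}\delta_w$ in Lemma 5(a), and define
$$f_{\rm in}=H^{-1}\big(\mathcal L_D^{-1}\delta_w+\alpha a_i\varphi_++\beta\bar a_i\varphi_-\big),\qquad f_{\rm out}=\alpha[1/z]+\beta\bar\tau\,\Theta\overline{[1/z]}.$$
Take $\rho=R_i^{2/3}$, so that $\rho/R_i^2=\rho^{-2}$. On $|z|\asymp\rho$, both $Hf_{\rm in}$ and $Hf_{\rm out}$ equal
$$\alpha u\,(1/z+a_i)+\beta\Theta_q\bar u\,(1/\bar z+\bar a_i)+O(\rho^{-2+\varepsilon}).$$
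Put $f=\eta_\rho f_{\rm in}+(1-\eta_\rho)f_{\rm out}$. Then $\mathcal Lf=H(w)^{-1}\delta_w+s$, with $s$ supported in $|z|\ge\rho/2$. By the matching just shown and (4.1),
$$|s|\le C\rho^{-3+\varepsilon}1_{|z|\le3\rho}+Cd^{-2}|z|^{-1}1_{|z|\ge\rho}.$$
Splitting the last term at $|z|=R_i/2$ gives
$$\|s\|_{4/3}=O(\rho^{-3/2+\varepsilon}+R_i^{-1})=O(\rho^{-3/2+\varepsilon}).$$
By (4.3), $\mathcal L^{-1}s(b)=O(\rho^{-2+\varepsilon})=O(R_i^{-5/4})$. Hence
$$H(b)\mathcal L^{-1}(b,w)H(w)^{-1}=H(b)f_{\rm in}(b)+O(R_i^{-5/4}).$$
Conjugating by $F_q$ gives (4.2). ∎

## 5. Coulomb's law for defects

Write $\Pi(\mathbf x)=\prod_{i<j}|x_i-x_j|^{q_iq_j/2}$.

Suppose that $\sum q_i=0$, and choose $F\to1$ at infinity. Then $\mathcal K$ differs in finitely many entries from $K\oplus I$, where $I$ pairs auxiliary rows with auxiliary columns. Define
$$\mathcal Z(\mathcal K)=\big|\det\big(I+(\mathcal K-K\oplus I)(K^{-1}\oplus I)\big)\big|.$$
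This is a finite determinant. It is unchanged by translations, by padding, and by finite row or column operations of determinant $\pm1$. If $\mathcal L$ is bijective, then $\mathcal Z(\mathcal K)\neq0$, and every finite modification $\mathcal K'$ satisfies
$$\mathcal Z(\mathcal K')/\mathcal Z(\mathcal K)=|\det(I+(\mathcal K'-\mathcal K)\mathcal K^{-1})|.\tag{5.1}$$

**Theorem 7.** *There is a function $c\ge0$ on defects, equal to $\mathcal Z$ in charge zero and with the same invariances, such that:*

(a) *$c(D)>0$ exactly when $D$ is regular. In that case, every $D'$ of the same charge satisfies $c(D')=c(D)\,|\det(I+(D'-D)D^{-1})|$.*

(b) *For any fixed defects $D_i$, the glued matrix satisfies $c(\mathcal K)=\big(\prod_ic(D_i)+O(R^{-1/4})\big)\Pi(\mathbf x)$.*

*Proof.* Fix a regular reference defect $D^{(q)}$ of each charge. Take $D^{(0)}=K$ and $D^{(2)}=K[b_1,b_2]$. Take $D^{(-2)}$ of the transposed form, with columns $\delta_{w_1},\delta_{w_2}$. In Steps 1–4, $\mathcal Z(\mathbf x)$ refers to a neutral configuration of reference defects.

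*Step 1: one move.* Fix $e\in\Lambda\setminus\{0\}$. Moving $x_i$ to $x_i+e$ amounts to replacing the defect at $x_i$ by a fixed regular defect of the same charge, namely its translate. Insert (4.2) into (5.1). The leading determinant is nonzero by regularity. So the move changes $\log\mathcal Z$ by
$$\mu_{q_i}+\operatorname{Re}(\kappa_{q_i}a_i)+O(R_i^{-5/4}),\tag{5.2}$$
where $\mu_q\in\mathbb R$ and $\kappa_q\in\mathbb C$ depend only on $q$ and $e$.

*Step 2: $\mu_q=0$ and $\kappa_q=qe$.* Moving every defect by $e$ leaves $\mathcal Z$ unchanged. Take $x_i=Ny_i$ with distinct $y_i\in\Lambda$, sum (5.2), and let $N\to\infty$. The first two orders give
$$\sum_i\mu_{q_i}=0,\qquad\operatorname{Re}\sum_{i<j}\frac{q_j\kappa_{q_i}-q_i\kappa_{q_j}}{y_i-y_j}=0.$$
The first identity holds for all neutral families, so $\mu_q=q\mu_2/2$. In the second, use the charges $(q,2,-q-2)$ and send $y_3$ to infinity. Since $y_1-y_2$ is arbitrary, $\kappa_q=q\kappa_2/2$.

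For charge $2$ at $x$ and charge $-2$ at $0$, Lemma 1(b) gives
$$\mathcal Z=\big|\det\big(K^{-1}(b_k+x,w_l)\big)_{k,l=1,2}\big|\sim C|x|^{-2},\qquad C>0.$$
Here $a_1=-1/x$. Sum (5.2) from $x=Ny$ to $x=N(y+e)$, where $|y|>|e|$. We get
$$N\mu_2-\operatorname{Re}\Big(\frac{\kappa_2}{e}\log\Big(1+\frac ey\Big)\Big)=-2\operatorname{Re}\log\Big(1+\frac ey\Big)+o(1).$$
Hence $\mu_2=0$. Varying $y$ gives $\kappa_2=2e$.

*Step 3: integration.* The move changes $\log\Pi$ by $q_i\operatorname{Re}(ea_i)+O(R_i^{-2})$. So it changes $\Psi=\log(\mathcal Z/\Pi)$ by $O(R_i^{-5/4})$. We use only steps by $\pm$ two basis vectors of $\Lambda$. Let $e$ be one of them.

Order the points by $\operatorname{Re}(x_i\bar e)$. Starting with the last, move the $k$-th point by $kNe$. After $s$ steps, the moving point is at distance at least $\max(R,|e|\min(s,N))$ from all the others. The total change in $\Psi$ is therefore $O(R^{-1/4}+N^{-1/4})$.

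The resulting configuration is $N\mathbf y+O_{\mathbf x}(1)$, where $\mathbf y$ is a permutation of $(e,2e,\dots,ne)$. The space of $n$ distinct labelled points in $\mathbb C$ is connected. So any two such configurations can be joined by $O(N)$ steps with separation of order $N$, which change $\Psi$ by $O(N^{-1/4})$.

Letting $N\to\infty$, we see that the values of $\Psi$ at any two configurations with separation at least $R$ differ by $O(R^{-1/4})$. Thus
$$\Psi(\mathbf x)=\Psi_\infty(q_1,\dots,q_n)+O(R^{-1/4}),$$
with $\Psi_\infty$ symmetric.

*Step 4: the constant factorises.* Move two fixed neutral configurations far apart. Since $K^{-1}$ tends to zero, $\mathcal Z$ tends to the product of their determinants. By neutrality, $\Pi$ factorises in the limit too. So $\Psi_\infty$ is additive under unions of neutral multisets.

Let $\mathbf m_q$ be the multiset consisting of $q$ and $|q|$ copies of $-\operatorname{sgn}q$. Put
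$$\phi(q)=\Psi_\infty(\mathbf m_q)-\tfrac{|q|}2\Psi_\infty(1,-1),\qquad \phi(0)=0.$$
The union of the $\mathbf m_{q_i}$ consists of $(q_1,\dots,q_n)$ and $\frac12\sum|q_i|$ pairs $(1,-1)$. Hence $\Psi_\infty(q_1,\dots,q_n)=\sum_i\phi(q_i)$.

*Step 5: arbitrary defects.* For $D$ of charge $q$, define
$$c(D)=e^{\phi(q)}\big|\det\big(I+(D-D^{(q)})(D^{(q)})^{-1}\big)\big|.$$
Then (a) holds, and $c=\mathcal Z$ in charge zero. Replace all the reference defects at once in (5.1), and conjugate by $F$. By Proposition 6, the off-diagonal blocks are $O(R^{-1/2})$, and the diagonal blocks are within $O(1/R)$ of their one-defect values. This proves (b) for neutral families.

In particular,
$$c(D)=\lim_{y\to\infty}|y|^{q^2/2}\,\mathcal Z\big(D\text{ at }0,\ D^{(-q)}\text{ at }y\big)\big/c(D^{(-q)}),\tag{5.3}$$
so $c$ has the invariances of $\mathcal Z$. For a family of total charge $q$, add $D^{(-q)}$ at $y$, apply the neutral case, and let $y\to\infty$. The error is uniform in $y$, so (5.3) for the defect $\mathcal K$ gives (b). ∎

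## 6. From defects to holes

Let $O$ have charge $q$. For each $s\in O$, choose a dual path from the face containing $0$ to a face incident to $s$, and flip the signs of $K_q$ on the edges it crosses. Then delete the rows and columns in $O$. Call the result $K^O$.

Since $|O|\equiv q\pmod 2$, Kasteleyn's rule for $K$ gives the following. For each simple cycle of $G\setminus O$ of length $2k$ that encloses $l$ vertices of $G\setminus O$,
$$\prod_{wb\in\text{cycle}}\operatorname{sgn}K^O(w,b)=(-1)^{k+1+l}.\tag{6.1}$$

Let $D_O$ be the direct sum of $K^O$ and a permutation matrix indexed by $O$ and $|q|$ auxiliary indices. This is a defect of charge $q$. Define
$$\omega(O)=c(D_O).$$
The choices made affect $D_O$ only by signs and permutations. Gluing the $D_{O_i}$ gives $D_{\bigcup(O_i+x_i)}$, up to signs, permutations and padding. So Theorem 7 proves Theorem A(2).

*Proof of Theorem A(1).* Let $q=0$ and $V=D_O-K$. For $\tau\in(S^1)^2$, let $K_N^\tau$ be $K$ on the torus, twisted by $\tau$ along two seams away from $V$. Then $|\det K_N^\tau|\le Z(G_N)$. Kasteleyn's formula on the torus is
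$$Z(G_N)=\tfrac12\Big|\sum_{\tau\in\{\pm1\}^2}\epsilon_\tau\det K_N^\tau\Big|.$$
Up to a common factor, the signs $\epsilon_\tau$ are determined by the Kasteleyn signs along two cycles generating the homology [CR].

Deleting $s\in O$ is equivalent to attaching a pendant edge to $s$ in the chosen face. Our flips produce Kasteleyn signs on this modified graph, and they do not affect distant cycles. Hence the same formula, with $K_N^\tau+V$ in place of $K_N^\tau$, gives $Z(G_N\setminus O)$. It suffices to show, for $\tau\in\{\pm1\}^2$, that
$$\det(K_N^\tau+V)-\det K_N^\tau\,\det(I+VK^{-1})=o(Z(G_N)).\tag{6.2}$$

The number $|\det K_N^\tau|$ is the product of $|P|$ over a grid of mesh $2\pi/N$ that is symmetric under $\theta\mapsto-\theta$. The entries of $(K_N^\tau)^{-1}$ near $O$ are Riemann sums for $K^{-1}$ over this grid. Let $t$ be the distance from the grid to the zeros of $P$. If $t\ge N^{-3/2}$, the Riemann sums converge and (6.2) follows.

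Suppose $t<N^{-3/2}$. Set aside the grid point nearest to each zero, and let $P_*$ be the product of $|P|$ over the others. Then $|\det K_N^\tau|\asymp t^2P_*$. On the indices of $V$, the inverse is $K^{-1}+o(1)$ plus a matrix of rank at most two and size $O(N^{-2}t^{-1})$. So the left side of (6.2) is
$$P_*\big(o(1)\,t^2+O(tN^{-2})+O(N^{-4})\big)=o(N^{-3}P_*).$$
This also holds for $t=0$, by continuity in $\tau$.

Now shift the grid by a vector of length $2N^{-3/2}$. The linear change in $\log P_*$ vanishes because $|P|$ is even. The remainder is $O(N^{-3}\cdot N^2\log N)=o(1)$. The shifted determinant therefore has modulus of order $N^{-3}P_*$. It is at most $Z(G_N)$, which proves (6.2). ∎

## 7. Positivity

We must show that $D_O$ is regular exactly when $\Omega=G\setminus O$ has a perfect matching.

If $\Omega$ has none, Hall's theorem for locally finite graphs gives a finite set $S$ of one colour with fewer than $|S|$ neighbours. Then $K^O$ or its transpose has a finitely supported null vector, so $D_O$ is not regular.

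Assume from now on that $\Omega$ has a perfect matching $M$.

**Lemma 8.** (a) *For a finite set $S\subset\Omega$ of one colour, the square submatrix of $K^O$ on $S\cup M(S)$ is invertible.*

(b) *If $K^Of=0$, $gK^O=0$, and the flow $J=gK^Of$ is in $\ell^2$, then $J=0$.*

*Proof.* (a) An $M$-alternating cycle encloses an even number of vertices of $\Omega$. By (6.1), all terms of the determinant have the sign of the term given by $M$.

(b) We may take $f,g$ real. Orient each edge with $J\ne0$ in the direction of the flow. We first claim that a simple cycle $\mathcal C$ cannot be directed, even if the equations for $f,g$ are assumed only on the set $I$ of vertices of $\Omega$ strictly inside $\mathcal C$.

Take a counterexample $(\mathcal C,f,g)$ enclosing the fewest faces, and let $2k$ be its length. The product of $J$ along $\mathcal C$ has sign $(-1)^k$. Each value of $f$ and $g$ occurs twice in this product, so (6.1) shows that $|I|$ is odd. Thus an edge $wb$ of $M$ joins $I$ to $\mathcal C$. By symmetry, assume $w\in I$ and $b\in\mathcal C$. Then $f(b)\ne0$.

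By (a), there is a function $g'$ supported on $\{w\}\cup M(I\cap B)$, with $g'(w)=1$, that satisfies the equations on $I\cap B$. Adding a small multiple of $g'$ to $g$ keeps $\mathcal C$ directed and makes $J(wb)\ne0$.

Follow the flow from this edge into $I$, forwards or backwards. By conservation we find either a directed cycle inside $\mathcal C$, or a directed path through $I$ with both ends on $\mathcal C$. Such a path closes up along $\mathcal C$. In both cases we get a directed cycle enclosing fewer faces. This proves the claim.

Write $J$ as the gradient of a function $\psi$ on the faces of $G$. The boundary of a finite component of $\{\psi>t\}$ or $\{\psi<t\}$ would contain a directed cycle. So all these components are infinite. If $\psi$ is not constant, its oscillation over the faces meeting each large circle is therefore bounded below. By Cauchy–Schwarz, the edges within bounded distance of $|z|=\rho$ contribute at least a constant times $1/\rho$ to $\sum J^2$. This contradicts $J\in\ell^2$. ∎

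For $k\equiv q\pmod2$, put
$$\mathcal N_k=\{f:K^Of=0,\ f/F_k\in\ell^4\},\qquad \mathcal N_k^*=\{g:gK^O=0,\ gF_k\in\ell^4\}.$$
Lemma 4 gives
$$\dim\mathcal N_k-\dim\mathcal N_k^*=k-q.\tag{7.1}$$
Lemma 8(b) gives
$$g(w)f(b)=0\quad\text{on all edges of }\Omega,\qquad f\in\mathcal N_k,\ g\in\mathcal N_k^*.\tag{7.2}$$
Apply Lemma 5(a) with a regular defect of charge $k$. Every $f\in\mathcal N_k$ has the form
$$f=\alpha\,uF_k/z+\beta\,\overline{uF_k/z}+O(r^{k/2-2+\varepsilon}),\tag{7.3}$$
and $\alpha=\beta=0$ implies $f\in\mathcal N_{k-2}$. Elements of $\mathcal N_k^*$ have the analogous expansion in $v/(zF_k)$ and its conjugate. If both coefficients vanish, the element lies in $\mathcal N^*_{k+2}$.

**Lemma 9.** *$\bigcap_k\mathcal N_k=0$ and $\bigcap_k\mathcal N^*_k=0$.*

*Proof.* By symmetry it suffices to treat $f\in\bigcap_k\mathcal N_k$. As $k\to-\infty$, $\dim\mathcal N_k$ stabilises. For very negative $k$, (7.1) then gives $\dim\mathcal N_k^*=\dim\mathcal N_{k+2}^*+2$. So the coefficient map $\mathcal N_k^*\to\mathbb C^2$ is onto.

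Choose $g$ with coefficients $(1,0)$. It is nonzero at every distant vertex where $v\ne0$. By (7.2), $f$ vanishes at all neighbours of such vertices.

Let $G'$ be the subgraph supporting the periodic flow $vKu$. By Lemma 1(c), its image in the torus contains cycles in two independent homology classes. Their lifts cut the plane into bounded pieces, so deleting the vertices of $G'$ from $G$ leaves only finite components.

The edges of $\Omega$ incident to $\operatorname{supp}f$ form a graph containing only finitely many vertices of $G'$. Its components are therefore finite. The restriction of $f$ to each component is a finitely supported null vector, and it vanishes by Lemma 8(a). ∎

*Proof of Theorem A(3).* Suppose $D_O$ is not regular. By (7.1), there are nonzero real $f\in\mathcal N_q$ and $g\in\mathcal N_q^*$. By Lemma 9 and (7.3), for some $k$ and some $\alpha\ne0$,
$$f=\operatorname{Re}(\alpha uF_k/z)+o(r^{k/2-1}).$$
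There is a similar formula for $g$.

Translate along a suitable sequence $x\to\infty$ and normalise. Then $|f|$ and $|g|$ converge pointwise to $|\operatorname{Re}(\alpha'u)|$ and $|\operatorname{Re}(\beta'v)|$, with $\alpha'\beta'\ne0$. By (7.2), the flow $\operatorname{Re}(\beta'v)K\operatorname{Re}(\alpha'u)$ vanishes identically. But by Lemma 1(c), its mean current is the real part of a nonzero multiple of $\mathbf p$, which is not zero. This is a contradiction. ∎

*Uniqueness.* The graph $G$ has a perfect matching $M$, since $P\not\equiv0$. Choose $b$ with $u(b)\ne0$. If $G\setminus\{b\}$ had no perfect matching, there would be a finite white set $S$ whose neighbourhood in $G$ is $M(S)$ and contains $b$. Lemma 8(a) would then force $u(b)=0$. So $\omega(\{b\})>0$. Likewise $\omega(\{w\})>0$ for some $w$.

Properties (1) and (2) determine $\prod\omega(O_i)$ for every neutral family. Neutralising $O$ with copies of $b$ or $w$ shows that they determine $\omega(O)$ up to $t^{q(O)}$. This completes the proof of Theorem A. ∎

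## 8. Proof of Theorem B

We now take the hexagonal lattice, with $K=1$ on every edge. By uniqueness, the normalised $\omega$ is invariant under all lattice symmetries. Adding forced lozenges to a hole does not change $\omega$, since $\omega$ is determined by torus correlations. Write $\triangle_k$ for a triangle of side $k$.

### Initial values

Two opposite triangles of side $2$ at distance $R$ have correlation asymptotic to $3/(4\pi^2R^2)$ [C09, Theorem 2.1]. So $\omega(\triangle_2)=\sqrt3/(2\pi)$.

Let $w_jb_j$, $j\in\mathbb Z$, be the edges crossing a line of the triangular lattice. Integrating out one Fourier variable gives
$$K^{-1}(b_j,w_l)=\frac1{2\pi}\int_{2\pi/3}^{4\pi/3}e^{i(j-l)\theta}\,d\theta.$$
To remove $b_0$ and $w_k$, we flip the signs of the edges numbered $1,\dots,k-1$. This gives
$$\omega(\{b_0,w_k\})=\tfrac12\Big|\det\big(\delta_{jl}-2K^{-1}(b_j,w_l)\big)_{0\le j<k,\ 1\le l\le k}\Big|.$$
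The case $k=1$ gives $\omega(S_{1,1,0,0})=\sqrt3/(2\pi)$.

The determinant is Toeplitz. Up to a constant of modulus one, its symbol is a product of two pure Fisher–Hartwig jumps with the same exponent $\beta=\pm\frac12$, at points $z_1,z_2$ of the unit circle with $|z_1-z_2|=\sqrt3$. For such a symbol, Ehrhardt's theorem ([Eh]; see [DIK, Theorem 1.1]) states that the modulus of the determinant is asymptotic to
$$k^{-2\beta^2}|z_1-z_2|^{2\beta^2}\,\mathrm H(\beta)^2\,\mathrm H(-\beta)^2.$$
Since $\mathrm H(\frac12)=\sqrt\pi\,\mathrm H(-\frac12)$, we get $\omega(\triangle_1)^2=3^{1/4}\mathrm H(\frac12)^4/(2\pi)$. All these values agree with Theorem B.

### Adding two monomers

Label black vertices by triples $\mathbf a=(a_0,a_1,a_2)\in\mathbb Z^3$ with sum $-m-1$, and white vertices by triples with sum $-m-2$. A white vertex is adjacent to the three triples obtained by increasing one coordinate by $1$. Put
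$$\zeta=e^{2\pi i/3},\qquad z=\frac1{\sqrt3}\sum_ja_j\zeta^j,\qquad u=\zeta^{a_1+2a_2}.$$

The shamrock $S=S_{m,n_0,n_1,n_2}$ consists of the core $\{a_0,a_1,a_2<0\}$ and the three lobes $\{a_j\ge-m-n_j,\ a_{j\pm1}\ge0\}$, with indices modulo $3$. Put $n=m+\sum n_j$. The charge is $q=n-2m$. The three lines bounding the core cut the complement of $S$ into six regions, each a union of half-infinite strips. So the complement can be tiled, and $D=D_S$ is regular.

Suppose that $K^S\varphi=0$ and $\varphi=\pm\gamma\,uz^{q/2}(1+o(1))$, with a constant $|\gamma|=1$. Put $\Delta(b_1,b_2)=2|\operatorname{Im}\varphi(b_1)\bar\varphi(b_2)|$. We claim that
$$c(D[b_1,b_2])=\omega(S)\,\Delta(b_1,b_2)/(2\pi).\tag{8.1}$$

Indeed, $\mathcal N^*_{q+2}\subset\mathcal N^*_q=0$. By (7.1), $\mathcal N_{q+2}$ is two-dimensional, so it is spanned by $\varphi,\bar\varphi$. Theorem 7(a) shows that $c(D[b_1,b_2])$ is a constant multiple of $\Delta(b_1,b_2)$. To find the constant, let $b_1,b_2$ be two corners of a triangle of side $2$ at a distant point $x$. They force the rest of that triangle. Then $\Delta\sim\sqrt3|x|^q$, while Theorem 7(b) gives $c(D[b_1,b_2])\sim\omega(S)\,\omega(\triangle_2)|x|^q$. This proves (8.1).

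### The solution $\varphi$

The discrete exponentials (compare [Ke])
$$\mathcal E_\lambda(\mathbf a)=u(\mathbf a)\prod_j(1-\zeta^j\lambda)^{a_j}$$
satisfy $K\mathcal E_\lambda=0$, because $\sum_j\zeta^j(1-\zeta^j\lambda)=0$. They are $O(\lambda^{-m-1})$ as $\lambda\to\infty$. Define $h$ by termwise integration of
$$h^{(m)}(\lambda)=\lambda^{-n/2-1}\prod_j(1-\zeta^j\lambda)^{n_j}.$$
It is a combination of powers $\lambda^s$ with $-\frac q2-1\le s\le\frac q2+m-1$. For even $n$, the terms with $0\le s<m$ carry a factor $\log\lambda$.

In the half-plane $a_j\ge0$, set
$$\Phi(\mathbf a)=\sum_{k=0}^2\operatorname*{Res}_{\lambda=\zeta^{-k}}h(\lambda)\mathcal E_\lambda(\mathbf a),$$
with the $\lambda$-plane cut along the ray through $\zeta^{-j}$, where there is no pole. This solves $K\Phi=0$ in that half-plane. On the overlap of two half-planes, the cut can be rotated from one ray to the other without meeting a pole. A full rotation multiplies $h$ by $(-1)^n$ and adds a polynomial of degree less than $m$, which contributes zero total residue. So $\Phi$ has monodromy $(-1)^q$ around the core.

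On lobe $j$, the function $\mathcal E_\lambda$ is a combination of the $(\lambda-\zeta^{-j})^{-l-1}$ with $m\le l<m+n_j$. For these $l$ we have $h^{(l)}(\zeta^{-j})=0$. So $\Phi$ vanishes on the lobes and, up to signs, is a null vector of $K^S$.

For large $|z|$, rotate the cut to the ray $\lambda=t\bar z/|z|$. It lies within $60^\circ$ of the cut belonging to the largest $a_j$, so no pole is met. Put $c_j=\operatorname{Re}(\zeta^j\bar z)/|z|$ and $\sigma=2t/(1+t^2)$. Then $a_j=\frac2{\sqrt3}|z|c_j-\frac{m+1}3$, and on the ray
$$|\mathcal E_\lambda|=(1+t^2)^{-(m+1)/2}\prod_j(1-\sigma c_j)^{a_j/2}\le C(1+t)^{-m-1}e^{-\delta|z|\sigma}$$
for some $\delta>0$. Here the factors with $|c_j|<\frac12$ are bounded. The others, of which there is at least one, give the exponential decay.

Write $\Phi$ as an integral over a keyhole contour with radii $1/|z|$ and $|z|$. Up to a logarithm, a term $\lambda^s$ contributes $O(|z|^{-s-1})$ from $|\lambda|\le1$ and $O(|z|^{s-m})$ from $|\lambda|\ge1$. So only the lowest term, on $|\lambda|\le1$, contributes at order $|z|^{q/2}$. There
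$$\mathcal E_\lambda=ue^{-\sqrt3z\lambda}+O\big(|z||\lambda|^2e^{-\delta'|z\lambda|}\big)$$
for some $\delta'>0$. Integrating by parts $m$ times and using Hankel's formula gives
$$\Phi=\pm i^n\,\frac{u\,(\sqrt3z)^{q/2}}{\Gamma(n/2+1)}\,(1+o(1)).$$
We may therefore take $\varphi=3^{-q/4}\,\Gamma(n/2+1)\,\Phi$.

### The recursion

Take $b_1=(0,-m-n_1-1,n_1)$ and $b_2=(0,n_2,-m-n_2-1)$. Removing them forces lozenges that enlarge lobes $1$ and $2$ by one. The additional sign flips can be placed on edges incident to removed vertices. Hence $c(D[b_1,b_2])=\omega(S_{m,n_0,n_1+1,n_2+1})$.

At $b_1$ and $b_2$, only the top term of a single pole contributes to $\Phi$. With $\lambda_1=e^{4\pi i/3}$ and $\lambda_2=e^{2\pi i/3}$,
$$\Phi(b_1)=\frac{(-1)^{m+1}n_1!}{(m+n_1)!}\,\zeta^{\,n_1-2m-2}\,\lambda_1^{-n/2-1}(1-\bar\zeta)^{n_0}(1-\zeta)^{n_1+n_2},$$
$$\Phi(b_2)=\frac{(-1)^{m+1}n_2!}{(m+n_2)!}\,\bar\zeta^{\,n_2-2m-2}\,\lambda_2^{-n/2-1}(1-\zeta)^{n_0}(1-\bar\zeta)^{n_1+n_2}.$$
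Since $1-\zeta=\sqrt3e^{-i\pi/6}$, their ratio has phase $(-1)^m\zeta$. So (8.1) gives
$$\frac{\omega(S_{m,n_0,n_1+1,n_2+1})}{\omega(S_{m,n_0,n_1,n_2})}=\frac{3^{(n+1)/2}}{2\pi}\,\Gamma(n/2+1)^2\,\frac{n_1!\,n_2!}{(m+n_1)!\,(m+n_2)!}.$$

The formula in Theorem B satisfies the same recursion, and by symmetry the recursion holds for every pair of lobes. The quotient of the two sides of Theorem B is therefore a function $\chi(m,\epsilon)$ of $m$ and the parity $\epsilon\in\{0,1\}$ of $n_0+n_1+n_2$.

The empty hole, the monomer and $S_{1,1,0,0}$ give $\chi(0,0)=\chi(0,1)=\chi(1,1)=1$. The bowties $S_{m,a,0,0}$ and $S_{a,m,0,0}$ are congruent, and the formula takes the same value on both. So $\chi(m,\epsilon)=\chi(\epsilon,m\bmod2)$. This gives first $\chi(m,0)=1$ and then $\chi(m,1)=1$, for all $m$. ∎
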